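\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithmic,algorithm}

\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\db}{\bar d}
\newcommand{\test}{\textsc{Test}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{Approximating the Reordering Buffer Problem\\ without Extra Buffer Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The reordering buffer problem (RBP) asks for a shortest route on which a server can handle a sequence of $n$ requests in a metric space, when its only means of changing their order is a buffer that holds $k$ requests. For the offline problem, Barman, Chawla and Umboh (2012) approximated the cost within a constant on trees and within $O(\log n)$ on general metrics, using a buffer of capacity $4k+1$.

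We show that the extra space is unnecessary and that the logarithmic factor can be reduced exponentially. With a buffer of capacity exactly $k$, we obtain a deterministic $O(1)$-approximation on weighted trees and a randomized $O(\log\log k)$-approximation on general metrics. To our knowledge, no polynomial-time constant-factor approximation was known even for lines or weighted stars, and no sublogarithmic ratio was known for general metrics even with a buffer of capacity $O(k)$.
\end{abstract}

\section{Introduction}

An instance of the reordering buffer problem (RBP) presents a server with a sequence of requests, each located in a metric space. The requests enter a buffer of capacity $k$ in the given order, and a request leaves the buffer when the server visits its location. We want to serve all of them while travelling as little as possible. The problem was introduced by R\"acke, Sohler and Westermann~\cite{RSW}. It models devices that pay for changing state and can postpone a limited amount of work: a line represents the arm of a disk, and a star represents the colors of a paint shop.

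We study the offline problem, which is NP-hard already on the uniform metric~\cite{CMSS}. For that metric Avigdor-Elgrabli and Rabani~\cite{AR} gave a constant-factor approximation. For weighted stars the best ratio we know of is $O(\log\log\log(k\omega))$, by Im and Moseley~\cite{IM15}, where $\omega$ is the ratio of the largest weight to the smallest. For the evenly spaced line, Khandekar and Pandit~\cite{KP} obtained a constant factor in quasi-polynomial time, and Gamzu and Segev~\cite{GS} a factor logarithmic in the number of points in polynomial time.

On trees and general metrics the best guarantees come from online algorithms. Improving on~\cite{ERW}, Englert and R\"acke~\cite{ER} achieved $O(\log D+\log k)$ on trees of hop-diameter $D$, and $O(\log k\log|V|)$ on a general metric with point set $V$. Kohler and R\"acke~\cite{KR} achieved $O(\log\Delta+\min\{\log|V|,\log k\})$, where $\Delta$ is the aspect ratio. Better ratios are known if the algorithm may use a larger buffer than the optimum. The work closest to ours is that of Barman, Chawla and Umboh~\cite{BCU}. With a buffer of capacity $4k+1$, they obtain ratio $9$ on trees and $O(\log n)$ on general metrics.

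We remove the extra buffer space from both results of~\cite{BCU}. With a buffer of capacity $k$, we give an $O(1)$-approximation on weighted trees (Theorem~\ref{thm:trees}) and an $O(\log\log k)$-approximation on general metrics (Theorem~\ref{thm:general}). The first result includes lines and weighted stars. The second does not depend on the number of points, the number of requests or the aspect ratio. We have not optimized constants, and our constant for trees is far larger than $9$. Whether general metrics admit a constant factor remains open.

\paragraph{Other Related Work:}
Our results cannot be obtained by running a bicriteria algorithm with a smaller capacity. Shrinking the buffer by a factor of four can raise the optimum on the line by a logarithmic factor~\cite{BCU}, and Bienkowski et al.~\cite{B+} showed the same for every constant factor greater than one.

One of our subproblems is to connect requests to a moving root within given time windows. For a fixed root, Bosman and Olver~\cite{BO} gave an approximation that is doubly logarithmic in the number of items or of time steps. We use their idea of sampling a fractional solution in one part of each window and reattaching the missed requests by means of the other part. Our version allows the root to move, and its loss depends only on the number of windows that are open at once.

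Our second LP uses the knapsack cover inequalities of Carr et al.~\cite{CFLP}, variants of which were applied to RBP in~\cite{IM15}. Covering the heavy elements outright and sampling for the remaining demand is a technique from partial covering~\cite{BGKR,IV}. The separate treatment of large and small capacities follows~\cite{CGK,BP}.

\paragraph{Techniques:}
Barman et al.\ find vertices that every solution must visit, and serve batches of requests by trips from these vertices. This discretizes time into windows of $2k+1$ requests, which is one source of their extra space. At a finer resolution a server can gain by \emph{staying} somewhere and serving requests as they arrive, and imitating a stay by trips from elsewhere can be very expensive.

Our first observation is that of two servers staying in different places, the one that can collect fewer new requests can be imitated by just two trips to both places. Consequently, from any distribution over short trajectories we can compute a sequence of \emph{anchors} from which a random trajectory can be imitated at each time with constant probability. If trips from these anchors do not lead to a good solution, we obtain a hyperplane that separates the distribution from the optimal trajectory. The ellipsoid method then finds good anchors.

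With the anchors fixed, we give each request a deadline. A first LP produces a schedule that meets the deadlines but may overflow the buffer. A second LP repairs the overflow by serving some requests early. If either LP is too expensive, its dual tells us which deadlines to move. The benefit of serving a set of requests early decays as their deadlines pass. On trees we split it, at constant loss, into parts that are constant over an interval of time, and we round these parts at constant loss. In general metrics some short detours remain, and we sample them at rate $O(\log\log k)$.

\section{Notation}

The metric is given by a connected graph $G=(V,E)$ with positive rational edge lengths. We write $d(u,v)$ for distance and $d(F)$ for the total length of a subgraph $F$. The server starts at $v_0$. The requests are $1,\dots,n$. Several may share a vertex, and we use the name of a request for its vertex as well. In \emph{step} $t$ the server reads request $t$ and then follows a walk, possibly of length zero, on which it serves buffered requests. A request $j\le t$ is \emph{pending} at time $t$ if it has not been served by the end of step $t$. A schedule is a solution if at most $k-1$ requests are pending at every time and none at time $n$. The least cost of a solution is $\OPT$.

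Intervals of time consist of integers. For a nonnegative vector $w$ we write $w(S)=\sum_{j\in S}w_j$, and $\|w\|$ for the sum of all its entries. Put
\[
L=\lceil\log_2(k+1)\rceil+1,\qquad
\gamma=\begin{cases}1&\text{if $G$ is a tree,}\\ \lceil 2\log_2L\rceil+2&\text{otherwise.}\end{cases}
\]
Our approximation ratio will be $O(\gamma)$. If $G$ is not a tree, then $2^\gamma\ge4L^2$, and ``polynomial time'' will mean expected polynomial time.

We use the ellipsoid method in the following form~\cite{GLS}. Suppose that a procedure, given a rational point of $\mathbf R^m$, either halts or returns an inequality of encoding length at most $\varphi$ that the point violates. Then after $\mathrm{poly}(m,\varphi)$ calls, either the procedure has halted or the inequalities returned have no common solution. We also need two standard facts about trees.

\begin{lemma}\label{lem:quota}
Consider a connected graph with nonnegative edge lengths, a root, and tokens placed on its vertices. The following can be computed in polynomial time.
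\begin{enumerate}
\item[(a)] For a given $q$, a tree containing the root and at least $q$ tokens whose length is at most twice the minimum, provided there are $q$ tokens.
\item[(b)] For given token weights $w\ge0$, a list of trees containing the root such that, for every connected subgraph $T$ containing the root, some listed $T'$ has $d(T')\le2d(T)$ and $w(T')\ge w(T)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Garg~\cite{Garg} gives a $2$-approximation for the shortest tree with a prescribed number of vertices. For (a), replace each token by $|V|+1$ leaves at distance zero. Attach $M$ further such leaves to the root, where $M$ exceeds the number of all other vertices, and ask for $M+q(|V|+1)$ vertices.

For (b), suppose there are $m$ tokens. Try each positive value $w_0$ for the largest weight on $T$. Drop the heavier tokens, replace each remaining token $j$ by $\lfloor2mw_j/w_0\rfloor$ tokens, and run (a) for every $q$. The rounding loses at most $w_0/2\le w(T)/2$. List also the tree consisting of the root.
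\end{proof}

The second fact is the bound behind the greedy online Steiner tree algorithm~\cite{IW}.

\begin{lemma}\label{lem:parents}
Let $u_0,\dots,u_m$ lie on a connected subgraph $T$. We can give each $u_p$, $p\ge1$, a parent of smaller index so that the distances to the parents sum to at most $2d(T)\lceil\log_2(m+1)\rceil$.
\end{lemma}

\begin{proof}
Order the points along a tour of length at most $2d(T)$ and group them into consecutive pairs. In each pair, make the point of smaller index the parent of the other, and remove the other. This costs at most $2d(T)$. After $\lceil\log_2(m+1)\rceil$ repetitions only $u_0$ is left.
\end{proof}

\section{Reduction to Trip Cover Problem}

This section reduces RBP to a problem in which the position of the server at the end of each step is prescribed.

\begin{definition}[Plan]
Fix vertices $a_0=v_0,a_1,\dots,a_n$, called \emph{anchors}. A \emph{trip} is a pair $(\tau,T)$, where $\tau\in[1,n]$ and $T$ is a connected subgraph containing $a_\tau$. A \emph{plan} $P$ consists of one trip $(\tau,T_\tau)$ for each $\tau$, and its length is $\sum_\tau d(T_\tau)$. Let $\sigma_P(j)$ be the first $\tau\ge j$ such that $j$ lies on $T_\tau$, or $\infty$ if there is none. The plan \emph{covers} time $t$ if at most $k-1$ requests $j\le t$ have $\sigma_P(j)>t$. The set of covered times is $C(P)$.
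\end{definition}

\begin{definition}[Trip Cover Problem (TCP)]
We are given an RBP instance, anchors, and a positive budget $\Lambda\ge\sum_td(a_{t-1},a_t)$. A plan is \emph{cheap} if its length is at most $\Lambda$. We must return either an RBP solution of cost $O(\gamma\Lambda+\OPT)$, or an \emph{obstruction}: a probability vector $\alpha$ on $[1,n]$ with $\alpha(C(P))\le1/100$ for every cheap plan $P$.
\end{definition}

Section~\ref{sec:tcp} solves TCP in polynomial time. Here we use obstructions to search for anchors.

The optimum lies between the length of a minimum spanning tree on $v_0$ and the requests and $n$ times that length. The case $\OPT=0$ is trivial. By trying $O(\log n)$ scalings of $d$ and keeping the cheapest solution found, we may therefore assume $n/2\le\OPT\le n$. Let $\db(u,v)=\lceil d(u,v)\rceil$, which is again a metric. Fix an optimal server that moves directly from each request it serves to the next one. It makes $n$ moves, so their total $\db$-length is at most $2n$. Throughout this section $\Lambda=15000n$.

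\begin{definition}[Sketch]
A \emph{sketch} $B$ consists of vertices $B_0=v_0,B_1,\dots,B_n$ and integers $0=o^B_0\le\dots\le o^B_n\le2n$ with $\db(B_{t-1},B_t)\le o^B_t-o^B_{t-1}$. A \emph{scale} is a power of two in $[1/8,4n]$. A \emph{piece} of $B$ is a triple $(\rho,I,v)$, where $\rho$ is a scale, $I$ is a maximal interval on which $\lfloor o^B_t/\rho\rfloor$ is constant, and $v=B_{\min I}$.
\end{definition}

Note that $\db(v,B_t)<\rho$ for all $t\in I$. The optimal server has a sketch $B^*$, which records its position and the $\db$-length of its moves up to the end of each step.

\paragraph{Example: two locations.}
Suppose that a feasible server waits at $v$ during steps $s+1,\dots,e$. In this period $q$ requests arrive at $v$, and $q'\ge q$ arrive at another vertex $v'$. The server stores the other $e-s-q$ requests, so it could store everything that arrives up to time $e-q'$. By that time at least $q$ requests have arrived at $v$ or $v'$. A single trip to both vertices at time $e-q'$ therefore frees as much space as the whole stay.

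\medskip
To generalize the example, consider a vertex $v$, a scale $\rho$ and times $s\le e$. Apply Lemma~\ref{lem:quota}(a), for every $q\ge0$, to the complete graph with lengths $\db$, with root $v$ and the requests $s+1,\dots,e$ as tokens. Among the outputs of length at most $2\rho$, let $H(v,\rho,s,e)$ be one with the most tokens, and let $\nu(v,\rho,s,e)$ be their number. No walk from $v$ of $\db$-length at most $\rho$ contains more tokens.

\begin{definition}[Helping pair]
Given anchors, a piece $(\rho,I',v')$ \emph{helps} a piece $(\rho,I,v)$ of the same scale if $I\cap I'=[s,e]$ is nonempty and
\begin{enumerate}
\item $6\rho\le\db(v,v')\le18\rho$;
\item for some $t\in[s,e]$, both $\db(a_t,v)$ and $\db(a_t,v')$ are at most $81\rho$;
\item $\nu(v',\rho,s,e)\ge\nu(v,\rho,s,e)$.
\end{enumerate}
We call $[s,e]$ the \emph{span} of the pair. For sketches $A,B$, let $m_t(A,B)$ be the number of pairs in which a piece of $A$ helps a piece of $B$ and the span contains $t$, plus one if $B_t=a_t$.
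\end{definition}

If $t$ is in the span of such a pair, then
\begin{equation}\label{eq:scale}
4\rho<\db(A_t,B_t)<20\rho .
\end{equation}
This leaves at most three scales, each with at most one pair. So $t$ is in at most three spans, and $m_t(A,B)\le4$.

\begin{lemma}\label{lem:imitate}
Suppose $\sum_t\db(a_{t-1},a_t)\le8n$. For every sketch $A$ there is a cheap plan that covers every $t\ge1$ with $m_t(A,B^*)\ge1$.
\end{lemma}

\begin{proof}
We build the plan in the metric $\db$. Replacing its edges by shortest paths of $G$ does not increase its length.

Take a pair in which a piece $(\rho,I',v')$ of $A$ helps a piece $(\rho,I,v)$ of $B^*$, with span $[s,e]$. Then $s\ge1$ by~\eqref{eq:scale}. Put $\nu'=\nu(v',\rho,s,e)\le e-s$. Form the union of the optimal walk in steps $\min I+1,\dots,\max I$, the tree $H(v',\rho,s,e)$, the path $a_s,\dots,a_e$, and the two connections given by condition~2. This union is connected. Add it to the trips at times $s$ and $e-\nu'$, and mark time $s$. Do this for all pairs, and mark also every $t\ge1$ with $B^*_t=a_t$.

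The trip at a marked time $t$ now contains $B^*_t$. Add to it the optimal walk since the previous marked time, or since the start if there is none. As a result, by each marked time the plan has served every request that the optimal server has served. In particular, marked times are covered.

Next we show that the span of the pair above is covered. Let $x$ be the number of requests $j\le s$ that the optimal server has pending at time $e$. Let $R$ be the set of requests in $[s+1,e]$ that it has served by time $e$. Then
\[
x+(e-s)-|R|\le k-1,\qquad |R|\le\nu(v,\rho,s,e)\le\nu'.
\]
After its trip at time $s$, the plan has at most $x$ requests $j\le s$ pending. For $t\in[s,e-\nu']$ it therefore has at most $x+(e-s)-\nu'\le k-1$ pending requests. Let $Q$ be the set of the $\nu'$ tokens of $H(v',\rho,s,e)$. They lie within $2\rho$ of $v'$, while $R$ lies within $\rho$ of $v$, so $Q\cap R=\emptyset$. Only $\nu'$ requests of $[s+1,e]$ arrive after time $e-\nu'$. Hence at least $|R|$ members of $Q\cup R$ have arrived by that time, and the plan has served them by that time. For $t\in[e-\nu',e]$ it thus has at most $x+(e-s)-|R|\le k-1$ pending requests.

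It remains to bound the length. Let $o_t=o^A_t+o^{B^*}_t$ and $r_t=\db(A_t,B^*_t)$, so that $r_0=0$ and $|r_t-r_{t'}|\le|o_t-o_{t'}|$. To a pair with scale $\rho$ and span $[s,e]$ assign the real interval $[o_s,o_s+\rho)$, which lies in $[0,5n]$ by~\eqref{eq:scale}. Suppose it meets the interval of a pair with scale $\rho'\ge\rho$ and span starting at $s'$. Then $20\rho>r_s\ge r_{s'}-\rho'>3\rho'$. So the intervals containing a given point $\xi$ have at most three different scales.

Distinct pairs of scale $\rho$ have distinct values of $\lfloor o^A_s/\rho\rfloor+\lfloor o^{B^*}_s/\rho\rfloor$, since both terms are nondecreasing in $s$. If the interval of the pair contains $\xi$, this value lies in $(\xi/\rho-3,\xi/\rho]$. Thus $\xi$ lies in at most nine intervals, and the scales of all pairs sum to at most $45n$.

Each pair contributes two copies of a graph of length at most $165\rho$ plus its anchor path. Each anchor edge belongs to at most three of these paths. The length of the plan is at most $2\cdot165\cdot45n+2\cdot3\cdot8n+2n\le\Lambda$.
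\end{proof}

\begin{lemma}\label{lem:anchors}
Let $A,B$ be independent samples from a distribution over sketches. Put $f_t(v)=\E\,\db(v,A_t)$, and for $t=1,\dots,n$ let $a_t$ minimize $f_t(v)+\db(a_{t-1},v)/4$ over $v\in V$. Then $\sum_t\db(a_{t-1},a_t)\le8n$, and $\E\,m_t(A,B)\ge1/12$ for every $t\ge1$.
\end{lemma}

\begin{proof}
We have $f_t(a_t)+\db(a_{t-1},a_t)/4\le f_t(a_{t-1})\le f_{t-1}(a_{t-1})+\E\,\db(A_{t-1},A_t)$. Summing over $t$ and using $f_0(a_0)=0$ gives the first claim.

Fix $t$ and a vertex $u$. Let $\delta=\db(a_t,u)$ and $p=\Pr[\db(A_t,u)<\delta/4]$. The choice of $a_t$ and the triangle inequality give
\[
\delta/4\ \ge\ f_t(a_t)-f_t(u)\ \ge\ p\delta/2-(1-p)\delta .
\]
Hence $p\le5/6$ (if $\delta=0$ then $p=0$). Now take $u=B_t$ and let $r=\db(A_t,B_t)$. With probability at least $1/6$ we have $\db(a_t,B_t)\le4r$, and therefore $\db(a_t,A_t)\le5r$.

Suppose this happens. If $r=0$, then $B_t=a_t$. Otherwise $1\le r\le4n$, so there is a scale with $8\rho\le r<16\rho$. The pieces of $A$ and $B$ of scale $\rho$ that contain $t$ satisfy conditions~1 and~2, and condition~3 holds in at least one direction. In both cases $m_t(A,B)+m_t(B,A)\ge1$. The two terms have the same expectation.
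\end{proof}

\begin{lemma}\label{lem:reduction}
A polynomial-time algorithm for TCP yields a polynomial-time $O(\gamma)$-approximation for RBP.
\end{lemma}

\begin{proof}
The number $M$ of possible pieces is polynomial. Represent a sketch by the incidence vector of its pieces, and let $\mathcal Z\subseteq[0,1]^M$ be the convex hull of these vectors.

We can maximize a linear function over $\mathcal Z$ by dynamic programming. The times with $o^B_t$ in a dyadic range $[i\rho,(i+1)\rho)$ form a possibly empty interval. Index a table by the range, the first and last of these times, and the values of $B_t$ and $o^B_t$ at both, with one further entry for the empty case. Store the largest total weight of the pieces of scale at most $\rho$ in the range. For $\rho\le1$ both $B_t$ and $o^B_t$ are constant, so the entry is immediate. A larger range is computed from its two halves; when both are nonempty, we check the single step that joins them. By the equivalence of optimization and separation~\cite{GLS}, we can separate over $\mathcal Z$ by inequalities of polynomial encoding length.

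Run the ellipsoid method with the following procedure. If the point $z$ is outside $\mathcal Z$, separate it. Otherwise $z$ is the mean of a distribution over sketches. Compute the anchors of Lemma~\ref{lem:anchors} and solve TCP. If this returns a solution, halt; its cost is $O(\gamma\OPT)$, since $\Lambda=O(\OPT)$. If it returns an obstruction $\alpha$, let
\[
\Phi(B)=\E_A\sum_t\alpha_t\,m_t(A,B).
\]
The event $B_t=v$ means that $B$ has a piece $(1,I,v)$ with $t\in I$. Hence $\Phi$ is a linear function of the incidence vector of $B$, with coefficients in $[0,2]$. Both the anchors and these coefficients can be computed from $z$ alone.

Lemma~\ref{lem:anchors} gives $\Phi(z)\ge1/12$. Lemma~\ref{lem:imitate}, the bound $m_t\le4$ and the definition of an obstruction give $\Phi(B^*)\le1/25$. Round the coefficients down to multiples of $1/(50M)$ to obtain $\Phi'$, and return the inequality $\Phi'\le1/25$. It is violated by $z$, because $1/12-1/50>1/25$. All the inequalities returned hold for $B^*$, so the procedure halts after polynomially many calls.
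\end{proof}

\section{Approximating the Trip Cover Problem}\label{sec:tcp}

From now on the anchors and the budget $\Lambda$ are fixed. We first reduce TCP to testing a vector of deadlines, and then implement the test with two LPs.

\subsection{Deadlines and certificates}

A \emph{deadline vector} assigns an integer $h(j)\in[j,n]$ to each request $j$. Let $K=2160$ and $\theta=1/(400K)$.

\begin{definition}[Certificates]
A \emph{delay certificate} for $h$ is a probability vector $\lambda$ on $\{j:h(j)<n\}$ such that every cheap plan $P$ satisfies
\[
\lambda(\{j:\sigma_P(j)\le h(j)\})\le\theta .
\]
An \emph{advance certificate} consists of a probability vector $\alpha$ on times and a vector $\beta\ge0$ on $\{j:h(j)>j\}$ with $\|\beta\|\le1$, such that every cheap plan $P$ satisfies
\[
\alpha(C(P))\le1/200+K\beta(\{j:\sigma_P(j)<h(j)\}).
\]
\end{definition}

We will construct a polynomial-time procedure $\test(h)$ that returns either an RBP solution of cost $O(\gamma\Lambda+\OPT)$ or a certificate for $h$. Algorithm~\ref{alg:adjust} uses the certificates to move the deadlines.

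\begin{algorithm}
\caption{Deadline adjustment}\label{alg:adjust}
\begin{algorithmic}[1]
\STATE $\xi_j\gets j-1/2$ for every request $j$
\WHILE{fewer than $2n^2$ advance certificates have been found}
\STATE Run $\test(h)$ with $h(j)=\lceil\xi_j\rceil$; if it finds a solution, return that solution
\STATE If it finds a delay certificate $\lambda$, set $\xi\gets\xi+\lambda/2$
\STATE If it finds an advance certificate $(\alpha,\beta)$, set $\xi\gets\xi-\beta/2$
\ENDWHILE
\RETURN the average of the vectors $\alpha$ found
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:adjust}
Algorithm~\ref{alg:adjust} solves TCP with at most $4n^2$ calls to $\test$.
\end{lemma}

\begin{proof}
The supports of $\lambda$ and $\beta$ ensure that $j-1<\xi_j\le n$ throughout, so $h$ is always a deadline vector. A delay certificate raises $\sum_j\xi_j$ by $1/2$, and an advance certificate lowers it by at most $1/2$. The net increase is at most $n^2/2$, and so delay certificates outnumber advance certificates by at most $n^2$. In particular there are at most $3n^2$ delay certificates. This gives at most $5n^2$ calls; we sharpen the count below.

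Suppose that the algorithm reaches its last line, and fix a cheap plan $P$. Consider
\[
\Psi=\sum_j\max\{0,\ \xi_j+1/2-\sigma_P(j)\},
\]
which is initially zero. A delay certificate raises the $j$th term by at most $\lambda_j/2$. It does so only if $\xi_j>\sigma_P(j)-1$, that is, only if $\sigma_P(j)\le h(j)$. So it raises $\Psi$ by at most $\theta/2$. An advance certificate raises no term. If $\sigma_P(j)<h(j)$, then the $j$th term exceeds $1/2$ and falls by exactly $\beta_j/2$.

Since $\Psi\ge0$, the quantities $\beta(\{j:\sigma_P(j)<h(j)\})$ sum to at most $3n^2\theta$ over the $2n^2$ advance certificates. The average of $\alpha(C(P))$ is therefore at most $1/200+2K\theta=1/100$.

For the count, note that this conclusion uses only that there are at most twice as many delay certificates as advance certificates. That holds whenever at least $n^2$ advance certificates have been found, which is the case after $4n^2$ calls. The loop may therefore be cut off at that point, and we do so.
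\end{proof}

The procedure $\test(h)$ first checks whether there is a time $t$ at which more than $2k$ requests satisfy $j\le t<h(j)$. A plan that covers such a time has $\sigma_P(j)\le t$ for at least half of these requests. So the unit vector at $t$ and the uniform distribution on these requests form an advance certificate. We may thus assume
\begin{equation}\label{eq:sparse}
|\{j:j\le t<h(j)\}|\le2k\qquad\text{for all }t.
\end{equation}

\subsection{The deadline LP}

For a trip $(\tau,T)$, let $S(\tau,T)$ be the set of requests $j$ on $T$ with $j\le\tau\le h(j)<n$. By~\eqref{eq:sparse} it has at most $2k+1$ elements. The following LP has a variable for each trip.
\begin{equation}\label{lp:deadline}\tag{LP1}
\boxed{\begin{aligned}
\text{minimize}\quad&\sum_{(\tau,T)}d(T)\,y_{\tau,T}\\
\text{subject to}\quad&\sum_{(\tau,T):\,j\in S(\tau,T)}y_{\tau,T}\ge1&&\forall j\text{ with }h(j)<n\\
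&y\ge0
\end{aligned}}
\end{equation}

\begin{lemma}\label{lem:lp1}
In polynomial time we can find either a delay certificate or a solution of~\eqref{lp:deadline} of value at most $4\Lambda/\theta$.
\end{lemma}

\begin{proof}
Apply the ellipsoid method to the system consisting of $\lambda\ge0$, $\|\lambda\|\ge4\Lambda/\theta$, and the dual constraints $\lambda(S(\tau,T))\le d(T)$. For each $\tau$, check only the trees listed by Lemma~\ref{lem:quota}(b), with root $a_\tau$ and weights $\lambda$ on the requests with $j\le\tau\le h(j)<n$.

If some $\lambda$ passes all checks, then $\lambda(S(\tau,T))\le4d(T)$ for every trip. Summing over the trips of a cheap plan shows that $\lambda/\|\lambda\|$ is a delay certificate. Otherwise we collect an infeasible system of polynomial size. By LP duality, the trips appearing in it support a solution of value less than $4\Lambda/\theta$.
\end{proof}

\begin{lemma}\label{lem:base}
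Given a solution $y$ of~\eqref{lp:deadline} of value $O(\Lambda)$, we can find in polynomial time a schedule of cost $O(\gamma\Lambda+\OPT)$ that visits $a_t$ in each step $t$ and serves each request $j$ by step $h(j)$.
\end{lemma}

\begin{proof}
In step $t$ the server follows a shortest path $\Pi_t$ from $a_{t-1}$ to $a_t$. In step $n$ it also tours all requests, at cost $O(\Lambda+\OPT)$. This takes care of the requests with $h(j)=n$, which we ignore below. For the others we attach trees to the walk, each of which is traversed twice. Let $Y$ be the value of $y$.

\emph{Trees.} This case is the hitting set argument of~\cite{BCU}. For an arc $(u,v)$, let $R(u,v)$ consist of the requests $j$ on the $u$-side of the edge for which all the paths $\Pi_t$, $t\in[j,h(j)]$, are on the $v$-side. Process the arcs so that all $(v,w)$ with $w\ne u$ come before $(u,v)$. Choose a minimal set
\[
M(u,v)\subseteq\{t:v\in\Pi_t\}\cup\bigcup_{w\ne u}M(v,w)
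\]
that meets $[j,h(j)]$ for every $j\in R(u,v)$. Such a set exists, because the union of the paths in the window of $j$ is connected, so either it contains $v$ or $j\in R(v,w)$ for some $w\ne u$. Add the edge $uv$ in each step of $M(u,v)$. By induction it is connected to that step's path. Every request $j$ either lies on a path in its window or belongs to $R(j,v)$ for some $v$, so it is served in time.

By minimality, each element of $M(u,v)$ is the only one in some window. Taking every other element gives at least $|M(u,v)|/2$ disjoint windows of requests in $R(u,v)$. So the trips that use $uv$ and have their anchor on the $v$-side have total weight at least $|M(u,v)|/2$. The added edges thus have length at most $2Y$.

\emph{General metrics.} Let $\mu(j)$ be the first time by which the trips with $j\in S(\tau,T)$ have total weight at least $1/2$. Then those with $\tau\ge\mu(j)$ also have weight at least $1/2$. Perform each trip independently with probability $\min\{1,2\gamma y_{\tau,T}\}$; their expected length is at most $2\gamma Y$. Call $j$ \emph{missed} if no performed trip at a time in $[j,\mu(j)]$ contains it. This has probability at most $\exp(-\gamma)$.

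For each trip $(\tau,T)$ in the support of $y$, apply Lemma~\ref{lem:parents} to $a_\tau$ followed by the requests $j\in S(\tau,T)$ with $\mu(j)\le\tau$, in decreasing order of $j$. The resulting tree has length at most $2Ld(T)$. Keep only the parent edges of missed requests. The top of each component is then either $a_\tau$ or a request $j'$ that is not missed.

In the first case, the component can be attached in step $\tau$. In the second case, a performed trip visits $j'$ at some time $\tau'\in[j',\mu(j')]$. Every other request $j$ of the component satisfies $j<j'\le\tau'\le\tau\le h(j)$, so the component can be attached in step $\tau'$.

Give each component the weight $2y_{\tau,T}$. This is a fractional cover of the missed requests by sets of size at most $2k+1$, and its expected cost is at most $4L\exp(-\gamma)Y$. The greedy algorithm rounds it at a loss of the harmonic number $H_{2k+1}\le L$~\cite{Chv}, so the components it chooses have expected length at most $Y$. We repeat the sampling until the total length is at most $2(2\gamma+1)Y$.
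\end{proof}

\subsection{The repair LP}

Call the schedule of Lemma~\ref{lem:base} the \emph{base}. Let $\sigma(j)\le h(j)$ be the step in which it serves $j$, and let $X[\tau,s]$ be the set of vertices it visits in steps $\tau,\dots,s$. For $\tau\le t$ and a set $S$ of requests, put
\[
W(\tau,t)=\{j\le\tau:\sigma(j)>t\},\qquad S_t=\{j\in S:\sigma(j)>t\}.
\]
Thus $W(t,t)$ is the set of requests pending at time $t$, and it has at most $2k$ elements by~\eqref{eq:sparse}. Time $t$ is \emph{overloaded} if $|W(t,t)|\ge k$. Its \emph{demand} $D_t$ is $|W(t,t)|-k+1$, rounded up to a power of two. The demands take at most $L$ values. We \emph{repair} $t$ by serving $D_t$ requests of $W(t,t)$ by step $t$. Repairing every overloaded time turns the base into a solution.

\begin{definition}[Items]
Each item $b$ has a cost $c_b$, a gain $g_b(t)$ at each overloaded time, and a set of requests $\load(b)$.
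\begin{enumerate}
\item A \emph{block} consists of times $\tau\le s\le e$, a set $Q\subseteq W(\tau,e)$ whose size is a power of two, and a subgraph $F$ connecting each request of $Q$ to $X[\tau,s]$. Its cost is $d(F)$, and its gain is zero outside $J=[s,e]$. It comes in two versions. The \emph{additive} version has load $Q$ and gain $\min\{1,|Q|/D_t\}$ at $t\in J$. The \emph{threshold} version has empty load, and its gain at $t\in J$ is $1$ if $|Q|\ge D_t$ and $0$ otherwise.
\item A \emph{detour} consists of a time $s$, a set $S\subseteq W(s,s)$, and a subgraph $F$ connecting each request of $S$ to $X[s,s]$. Its cost is $\gamma d(F)$ and its load is $S$. Its gain is $\min\{1,|S_t|/D_t\}$ at $t\ge s$ and zero before. We allow detours only if $G$ is not a tree.
\end{enumerate}
\end{definition}

To execute an item, the server traverses each component of $F$ when the base reaches it in the specified steps. This costs at most $2d(F)$ and serves $Q$, respectively $S$, by step $s$. We write $J_b$ and $Q_b$ for the interval and the set of a block $b$.
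\begin{equation}\label{lp:repair}\tag{LP2}
\boxed{\begin{aligned}
\text{minimize}\quad&\sum_bc_by_b\\
\text{subject to}\quad&\sum_bg_b(t)\,y_b\ge120&&\forall\text{ overloaded }t\\
&\sum_{b:\,j\in\load(b)}y_b\le1&&\forall j\\
&y\ge0
\end{aligned}}
\end{equation}
The dual has variables $\alpha_t\ge0$ for the overloaded times and $\beta_j\ge0$ for the requests. It maximizes $120\|\alpha\|-\|\beta\|$ subject to $\alpha\cdot g_b\le c_b+\beta(\load(b))$ for every item $b$. Sums involving $\alpha_t$ range over overloaded times only. Given $(\alpha,\beta)$, we check the dual constraints of the following polynomially many \emph{candidates}.

\paragraph{Candidate blocks.}
For each $\tau\le s\le e$ and each power of two $q\le|W(\tau,e)|$, contract $X[\tau,s]$ to a root. Place a token for each $j\in W(\tau,e)$ at the end of a new edge attached to $j$. This edge has length $\beta_j$ for the additive version and $0$ for the threshold version. Apply Lemma~\ref{lem:quota}(a) and keep $q$ of the tokens found. Blocks of the same version with the same $\tau,s,e,q$ have the same gain. So if no candidate is violated, then
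\begin{equation}\label{eq:block}
\alpha\cdot g_b\le2\bigl(c_b+\beta(\load(b))\bigr)\qquad\text{for every block }b.
\end{equation}

\paragraph{Candidate detours.}
Fix $\tau$ and $u\in W(\tau,\tau)$. For each overloaded $t\ge\sigma(u)$, apply Lemma~\ref{lem:quota}(a) with root $u$, tokens $W(\tau,t)$ and $q=D_t$. Let $Y(\tau,u,\delta)$ be the set of those $t$ for which there are too few tokens or the tree found is longer than $4\delta$. As $\delta\ge0$ varies, this gives at most $n+1$ sets $Y$. For each of them, apply Lemma~\ref{lem:quota}(b) with root $u$ and the weights
\[
w_j=\max\Bigl\{0,\ \sum_{t\in Y:\,t<\sigma(j)}\alpha_t/D_t-\beta_j\Bigr\}\qquad(j\le\tau).
\]
Each listed tree, with its requests of positive weight, is a candidate detour at time $\sigma(u)$.

Suppose that no candidate is violated. We claim that if $u$ and $S\subseteq W(\tau,\tau)$ lie on a connected subgraph of length at most $\delta$, then
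\begin{equation}\label{eq:detour}
\sum_{t\in Y(\tau,u,\delta)}\alpha_t|S_t|/D_t\le\beta(S)+4\gamma\delta .
\end{equation}
Indeed, for $Y=Y(\tau,u,\delta)$ some candidate $b$ has length at most $2\delta$ and a set $S'$ with $w(S')\ge w(S)/2$. For $t\in Y$ we have $|S'_t|<D_t$, since otherwise Lemma~\ref{lem:quota}(a) would have found a tree of length at most $4\delta$. The gain of $b$ is therefore not truncated on $Y$, and $w(S')\le\alpha\cdot g_b-\beta(S')\le2\gamma\delta$. The left side of~\eqref{eq:detour} is at most $\beta(S)+w(S)$, which proves the claim.

\medskip
To compare items with trips, we cut a set of requests into parts of geometrically growing size.

\begin{definition}[Slices]
Let $S\subseteq W(\tau,\tau)$ carry integer labels with $\tau<\ell(j)\le\sigma(j)$, and list it as $j_1,\dots,j_r$ by nonincreasing label. For $i\ge0$ put $e_i=\ell(j_{2^i})$ if $2^i\le r$, and $e_i=\tau$ otherwise. Put $e_{-1}=e_0$. For $2^i\le r$, the $i$th \emph{slice} consists of
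\[
Q_i=\{j_x:2^{i-1}<x\le2^i\}\qquad\text{and}\qquad J_i=[e_{i+1},e_i-1].
\]
\end{definition}

There are at most $L$ slices, since $r\le2k$. The sets $Q_i$ are disjoint, and so are the intervals $J_i$. The size of $Q_i$ is a power of two and its labels lie in $[e_i,e_{i-1}]$. Hence a slice with $J_i\ne\emptyset$ becomes an additive block once $Q_i$ is connected to $X[\tau,e_{i+1}]$. If $t\ge\tau$ and exactly $x\ge1$ labels exceed $t$, then $t\in J_i$ for $i=\lfloor\log_2x\rfloor$, and $|Q_i|\ge x/4$. So these blocks have total gain at least $\frac14\min\{1,x/D_t\}$ at $t$.

\begin{lemma}\label{lem:price}
Suppose that no candidate is violated. For every trip $(\tau,T)$ and every set $S\subseteq W(\tau,\tau)$ lying on $T$,
\[
\sum_{t\ge\tau}\alpha_t\min\{1,|S_t|/D_t\}\le100\gamma\,d(T)+9\beta(S).
\]
\end{lemma}

\begin{proof}
\emph{Trees.} Slice $S$ with the labels $\sigma$. Let $T^i\subseteq T$ be the subtree spanned by $a_\tau$ and $Q_i\cup Q_{i+1}\cup\cdots$. The set $X[\tau,e_{i+1}]$ is connected, and it contains $a_\tau$ and every $Q_{i'}$ with $i'\ge i+2$. It therefore contains $T^{i+2}$, so slice $i$ can be connected at cost $d(T^i)-d(T^{i+2})$. These costs sum to at most $2d(T)$. By~\eqref{eq:block}, the sum in the lemma is at most $8(2d(T)+\beta(S))$.

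\emph{General metrics.} Put $\delta=2d(T)/L$. By cutting a tour of $T$, partition $S$ into $m\le L$ nonempty groups $S^1,\dots,S^m$, each lying on a connected subgraph of length at most $\delta$. Let $u_p$ be a request of $S^p$ with the least value of $\sigma$, and let $\tau_p=\sigma(u_p)$. Number the groups so that $\tau_1\le\dots\le\tau_m$, and put $u_0=a_\tau$ and $\tau_0=\tau$. Then $u_p\in X[\tau,s]$ whenever $\tau_p\le s$. Choose parents for $u_1,\dots,u_m$ by Lemma~\ref{lem:parents}. The parent edges have total length at most $2\gamma d(T)$.

Let $Y_p=Y(\tau,u_p,\delta)$ and $x_t=\sum_{p:\,\tau_p>t}|S^p|$. Let $Z$ be the set of overloaded times $t$ such that $\tau_p\le t$ and $t\notin Y_p$ for some $p\ge1$. If $t\notin Z$, then every group has $\tau_p>t$ or $t\in Y_p$. So the sum in the lemma is at most
\begin{equation}\label{eq:three}
\sum_{t\ge\tau}\alpha_t\min\{1,x_t/D_t\}\ +\ \sum_p\sum_{t\in Y_p}\alpha_t|S^p_t|/D_t\ +\ \alpha(Z).
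\end{equation}

For the first term, give the label $\tau_p$ to all of $S^p$, and slice $S$ with each group listed consecutively. To connect $Q_i$, take the subgraph of each group $S^p$ that meets it, and follow parent edges from $u_p$ until reaching some $u_{p'}$ with $\tau_{p'}\le e_{i+1}$. At most $2L$ pairs of a group and a slice intersect, so the subgraphs cost at most $2L\delta=4d(T)$ in total. The parent edge of $u_p$ is used for slice $i$ only if $e_{i+1}<\tau_p\le e_{i-1}$, which holds for at most two values of $i$. The blocks thus cost at most $8\gamma d(T)$. By~\eqref{eq:block}, the first term is at most $64\gamma d(T)+8\beta(S)$.

By~\eqref{eq:detour}, the second term is at most $\beta(S)+4\gamma\delta L=\beta(S)+8\gamma d(T)$.

For the third term, consider each demand $D$ that occurs in $Z$. Let $t_D$ be the last time of $Z$ with this demand, and let $p_D$ be a group witnessing $t_D\in Z$. There is a tree of length at most $4\delta$ containing $u_{p_D}$ and $D$ requests of $W(\tau,t_D)$. Let $p'_D=\max\{p_{D'}:D'>D\}$, or $0$ if no larger demand occurs in $Z$. Form a threshold block from these $D$ requests, with the interval
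\[
\bigl[\tau_{\min\{p_D,p'_D\}},\ t_D\bigr].
\]
To connect it we need only the tree and parent edges of points $u_p$ with $p'_D<p\le p_D$. These index ranges are disjoint for different $D$. So the blocks cost at most $4\delta L+2\gamma d(T)\le10\gamma d(T)$ in total.

Given $t\in Z$, take the largest $D$ with $t\le t_D$. Then $D\ge D_t$. Every $D'>D$ has $\tau_{p_{D'}}\le t_{D'}<t$, so $\tau_{p'_D}\le t$. The block for $D$ therefore has gain $1$ at $t$. By~\eqref{eq:block}, $\alpha(Z)\le20\gamma d(T)$. Adding the three bounds in~\eqref{eq:three} completes the proof.
\end{proof}

\begin{lemma}\label{lem:lp2}
In polynomial time we can find either an advance certificate or a solution of~\eqref{lp:repair} of value $O(\gamma\Lambda)$.
\end{lemma}

\begin{proof}
Apply the ellipsoid method to the dual constraints together with
\[
120\|\alpha\|-\|\beta\|\ge120\cdot200^2\gamma\Lambda,
\]
checking only the candidates among the items. If we collect an infeasible system, then by duality its items support a solution of value $O(\gamma\Lambda)$.

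Otherwise some $(\alpha,\beta)$ passes all checks. Fix a cheap plan $P$, and let $S(\tau)=\{j:\sigma_P(j)=\tau<\sigma(j)\}$. These sets are disjoint, and $S(\tau)\subseteq W(\tau,\tau)$ lies on $T_\tau$. If $P$ covers an overloaded time $t$, then it has served all but $k-1$ requests of $W(t,t)$ by that time. Hence $\sum_{\tau\le t}|S(\tau)_t|\ge D_t/2$, and so $\sum_{\tau\le t}\min\{1,|S(\tau)_t|/D_t\}\ge1/2$. Summing Lemma~\ref{lem:price} over the trips of $P$ and using $\sigma\le h$, we get
\[
\alpha(C(P))\le200\gamma\Lambda+18\beta(\{j:\sigma_P(j)<h(j)\}).
\]
We have $\|\alpha\|\ge200^2\gamma\Lambda$ and $\|\beta\|\le120\|\alpha\|$. The entries $\beta_j$ with $h(j)=j$ never appear on the right, so we set them to zero. Since $K=18\cdot120$, the vectors $\alpha/\|\alpha\|$ and $\beta/(120\|\alpha\|)$ form an advance certificate.
\end{proof}

\subsection{Rounding the repair LP}

We begin with solutions that consist of blocks, which is all that is needed on trees. Different blocks may contain the same requests, so their gains need not add up. The load constraints limit this overlap.

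\begin{lemma}\label{lem:blocks}
Let $y\ge0$ be weights on blocks that satisfy the load constraints of~\eqref{lp:repair}. In polynomial time we can find blocks of total cost at most $3\sum_bc_by_b$ that repair every overloaded time $t$ with $\sum_bg_b(t)y_b\ge19$.
\end{lemma}

\begin{proof}
Say that $b$ is \emph{tall} at $t$ if $t\in J_b$ and $|Q_b|\ge D_t$. One such block repairs $t$.

\emph{Tall blocks.} First consider the times at which the tall blocks have weight at least $1$. They form an instance of priority line cover, and we recall the primal-dual algorithm for it (see~\cite{CGK}). Working with the support of $y$, select a time of largest demand at which no picked block is tall. Raise its dual variable until a block that is tall there becomes tight, and pick that block. When no such time is left, delete redundant blocks in reverse order.

At most two surviving blocks are tall at a selected time $t$. Otherwise one of three, say $b$, has its interval inside the union of the other two. When $b$ was considered for deletion, it was the only tall block at some time $t'$. The blocks picked before $t$ was selected were still present, so $t'$ could have been selected instead of $t$, and $D_{t'}\le D_t$. But then one of the other two blocks is tall at $t'$, a contradiction. The surviving blocks thus cost at most twice the dual value, hence at most $2\sum_bc_by_b$.

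\emph{Layers.} Every other time $t$ in the statement satisfies
\begin{equation}\label{eq:short}
\sum_{b\text{ additive}:\ t\in J_b,\ |Q_b|<D_t}y_b|Q_b|>18D_t .
\end{equation}
For a weight vector $z$ and any time $t$, write $z[t]=\sum_{b:\,t\in J_b}z_b$. For each size $q$, split the weights of the additive blocks of size $q$ into \emph{layers} as follows. While the remaining vector $y'$ is nonzero, remove from it a minimal vector $0\le z\le y'$ with $z[t]\ge\min\{2,y'[t]\}$ for all $t$. Such a vector is found by lowering the coordinates one at a time. There are at most $n$ layers of each size, because the load constraints bound the total weight of additive blocks by $n$.

By minimality, each block in the support of $z$ contains a time $t'$ with $z[t']\le2$. A block containing $t$ therefore contains the nearest such time on the left or on the right of $t$, and so $z[t]\le4$ for all $t$. Call a layer \emph{full} at $t$ if $z[t]\ge2$. For each $q$ and $t$, at most one layer has $0<z[t]<2$.

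\emph{Rounding the layers.} Process the layers in any order. Let $U_t$ be the set of requests of $W(t,t)$ that belong to a block which has been chosen from a layer and whose interval starts by time $t$. A block $b$ is \emph{fresh} at $t\in J_b$ if $|Q_b\cap U_t|\le|Q_b|/2$ just before the current layer is processed. All of $Q_b$ is pending in the base throughout $J_b$, so $Q_b\cap U_t$ grows with $t$. The times at which $b$ is fresh therefore form a prefix of $J_b$.

For the current layer $z$, consider the times at which its fresh blocks have weight at least $1$. Choose blocks so that at each of these times some chosen block is fresh. This is a problem of covering points by intervals. Its matrix is totally unimodular, so we can solve it at cost at most $\sum_bc_bz_b$. All layers together cost at most $\sum_bc_by_b$.

Suppose that $|U_t|<D_t$ at the end, and consider the layers that are full at $t$. A layer of size $q$ with fresh weight at least $1$ at $t$ added at least $q/2$ requests to $U_t$. So the sizes of these layers sum to less than $2D_t$. Each other full layer has weight more than $1$ on blocks that contain $t$ and were not fresh there, and so it has $\sum_bz_b|Q_b\cap U_t|>q/2$. By the load constraints, these quantities sum to at most $|U_t|$. So the sizes of these layers also sum to less than $2D_t$.

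Full layers thus contribute less than $16D_t$ to the left side of~\eqref{eq:short}. The other layers contribute at most $2q$ for each power of two $q<D_t$, which is less than $2D_t$ in total. So~\eqref{eq:short} fails at $t$. Every time satisfying~\eqref{eq:short} therefore has $|U_t|\ge D_t$ and is repaired.
\end{proof}

Slicing a detour into blocks may multiply its length by $L$. We first sample the detours, and show that almost all slices can then be discarded.

\begin{lemma}\label{lem:round}
Given a solution $y$ of~\eqref{lp:repair}, we can repair all overloaded times in polynomial time at cost $O(\sum_bc_by_b)$.
\end{lemma}

\begin{proof}
On trees this follows from Lemma~\ref{lem:blocks}. Otherwise, execute each detour $b$ independently with probability $\min\{1,\gamma y_b\}$. Since $c_b$ includes the factor $\gamma$, their expected length is at most $\sum_bc_by_b$.

In the fractional solution, replace each detour $(s,S,F)$ by its slices with nonempty intervals, taking $\tau=s$ and the labels $\sigma$. Each slice is an additive block with subgraph $F$ and the weight of the detour. The load constraints still hold, and the total gain at every overloaded time is at least $120/4=30$. Below, ``slice'' refers to these new blocks only.

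Let $J$ be a nonempty interval and $D$ a demand value. Call $(J,D)$ \emph{rich} if the slices with $J_b\supseteq J$ satisfy $\sum_by_b\min\{|Q_b|,D\}\ge5D$. Say that $(J,D)$ \emph{succeeds} if those among them that come from executed detours contain $D$ distinct requests. In that case every time in $J$ with demand $D$ is repaired.

We claim that a rich pair fails with probability at most $2^{-\gamma}$. Each detour has at most one slice containing $J$. Shrink the set $Q_b$ of each such slice to $\min\{|Q_b|,D\}$ elements, and let it arrive according to an independent Poisson process of rate $y_b$. While the union $U$ of the arrived sets has fewer than $D$ elements, it grows at expected rate
\[
\sum_by_b|Q_b\setminus U|\ge5D-|U|\ge4D,
\]
by the load constraints. When its size first reaches $D$, that size is less than $2D$. By optional stopping, the expected time until this happens is at most $1/2$. So the arrivals in any one unit of time contain $D$ distinct requests with probability at least $1/2$. A set arrives within $\gamma$ units with probability $1-\exp(-\gamma y_b)\le\min\{1,\gamma y_b\}$, so our sample dominates these arrivals. This proves the claim.

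For each slice $b$ and each demand value $D$, consider the longest prefix and the longest suffix of $J_b$ that form a rich pair with $D$, where they exist. Keep $b$ if one of these at most $2L$ pairs fails, and discard it otherwise. The kept slices of a detour have expected total cost at most $L\cdot2L\cdot2^{-\gamma}d(F)\le d(F)$.

Suppose that the discarded slices have total gain $\sum_bg_b(t)y_b\ge10$ at a time $t$. Let $b$ be a discarded slice containing $t$ whose interval is shortest. Every discarded slice containing $t$ contains an endpoint of $J_b$. So one of $[\min J_b,t]$ and $[t,\max J_b]$ forms a rich pair with $D_t$. Then $t$ lies in the longest rich prefix or suffix of $J_b$ for $D_t$. That pair succeeded, because $b$ was discarded, and so $t$ is repaired.

At every overloaded time that is not yet repaired, the original blocks and the kept slices therefore have total gain at least $20$. Lemma~\ref{lem:blocks} repairs these times with blocks of expected cost at most $3\sum_bc_by_b$. We repeat the sampling until the total length of the executed items is at most $8\sum_bc_by_b$.
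\end{proof}

This completes the procedure $\test(h)$. It checks~\eqref{eq:sparse} and then applies Lemmas~\ref{lem:lp1}, \ref{lem:base}, \ref{lem:lp2} and~\ref{lem:round} in turn, stopping if it obtains a certificate. If it obtains none, the repaired base is an RBP solution of cost $O(\gamma\Lambda+\OPT)$. Lemma~\ref{lem:adjust} then solves TCP, and Lemma~\ref{lem:reduction} gives an $O(\gamma)$-approximation for RBP. When $G$ is a tree, $\gamma=1$ and no step uses randomness.

\begin{theorem}\label{thm:trees}
On weighted trees, offline RBP has a deterministic polynomial-time algorithm that uses a buffer of capacity $k$ and returns a solution of cost $O(1)\cdot\OPT$.
\end{theorem}

For every other graph, $\gamma=O(\log\log(k+3))$.

\begin{theorem}\label{thm:general}
On general metrics, offline RBP has a randomized algorithm with expected polynomial running time that uses a buffer of capacity $k$ and always returns a solution of cost $O(\log\log(k+3))\cdot\OPT$.
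\end{theorem}

\begin{thebibliography}{99}
\small

\bibitem{AR} N.~Avigdor-Elgrabli and Y.~Rabani. A constant factor approximation algorithm for reordering buffer management. In \emph{SODA}, 2013. arXiv:1202.4504.

\bibitem{BP} N.~Bansal and K.~Pruhs. The geometry of scheduling. In \emph{FOCS}, 2010.

\bibitem{BCU} S.~Barman, S.~Chawla, and S.~Umboh. A bicriteria approximation for the reordering buffer problem. In \emph{ESA}, 2012. arXiv:1204.5823.

\bibitem{BGKR} S.~K. Bera, S.~Gupta, A.~Kumar, and S.~Roy. Approximation algorithms for the partition vertex cover problem. \emph{Theoretical Computer Science}, 555, 2014.

\bibitem{B+} M.~Bienkowski, M.~B\"ohm, {\L}.~Je\.z, P.~Lasko\'s-Grabowski, J.~Marcinkowski, J.~Sgall, A.~Spyra, and P.~Vesel\'y. Logarithmic price of buffer downscaling on line metrics. arXiv:1610.04915, 2016.

\bibitem{BO} T.~Bosman and N.~Olver. Improved approximation algorithms for inventory problems. In \emph{IPCO}, 2020. arXiv:1912.00101.

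\bibitem{CFLP} R.~D. Carr, L.~K. Fleischer, V.~J. Leung, and C.~A. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. In \emph{SODA}, 2000.

\bibitem{CGK} D.~Chakrabarty, E.~Grant, and J.~K\"onemann. On column-restricted and priority covering integer programs. In \emph{IPCO}, 2010.

\bibitem{CMSS} H.-L. Chan, N.~Megow, R.~van Stee, and R.~Sitters. The sorting buffer problem is NP-hard. arXiv:1009.4355, 2010.

\bibitem{Chv} V.~Chv\'atal. A greedy heuristic for the set-covering problem. \emph{Mathematics of Operations Research}, 4(3), 1979.

\bibitem{ER} M.~Englert and H.~R\"acke. Reordering buffers with logarithmic diameter dependency for trees. In \emph{SODA}, 2017.

\bibitem{ERW} M.~Englert, H.~R\"acke, and M.~Westermann. Reordering buffers for general metric spaces. \emph{Theory of Computing}, 6:27--46, 2010.

\bibitem{GS} I.~Gamzu and D.~Segev. Improved online algorithms for the sorting buffer problem on line metrics. \emph{ACM Transactions on Algorithms}, 6(1), 2009.

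\bibitem{Garg} N.~Garg. Saving an epsilon: a 2-approximation for the $k$-MST problem in graphs. In \emph{STOC}, 2005.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}, Chapter~6. Springer, 1988.

\bibitem{IM15} S.~Im and B.~Moseley. Weighted reordering buffer improved via variants of knapsack covering inequalities. In \emph{ICALP}, 2015.

\bibitem{IW} M.~Imase and B.~M. Waxman. Dynamic Steiner tree problem. \emph{SIAM Journal on Discrete Mathematics}, 4(3), 1991.

\bibitem{IV} T.~Inamdar and K.~Varadarajan. On the partition set cover problem. Preprint, 2018.

\bibitem{KP} R.~Khandekar and V.~Pandit. Offline sorting buffers on line. In \emph{ISAAC}, 2006.

\bibitem{KR} M.~Kohler and H.~R\"acke. Reordering buffer management with a logarithmic guarantee in general metric spaces. In \emph{ICALP}, 2017.

\bibitem{RSW} H.~R\"acke, C.~Sohler, and M.~Westermann. Online scheduling for sorting buffers. In \emph{ESA}, 2002.

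\end{thebibliography}

\end{document}
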